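\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bc}{\bm c}
\newcommand{\bh}{\bm h}
\newcommand{\bu}{\bm u}
\newcommand{\bv}{\bm v}
\newcommand{\bw}{\bm w}
\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}
\newcommand{\bz}{\bm z}
\newcommand{\bA}{\bm A}
\newcommand{\bB}{\bm B}
\newcommand{\bI}{\bm I}
\newcommand{\bJ}{\bm J}
\newcommand{\bP}{\bm P}
\newcommand{\bX}{\bm X}
\newcommand{\bY}{\bm Y}
\newcommand{\bsigma}{\bm\sigma}
\newcommand{\bSigma}{\bm\Sigma}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\what}{\widehat}
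\newcommand{\KL}{\mathsf{KL}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\samp}{\mathtt{samp}}
\newcommand{\Yes}{\textup{\textsc{Yes}}}
\newcommand{\No}{\textup{\textsc{No}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\epsilon}{\varepsilon}

\title{The optimal error of general-purpose Ising model free energy approximation and sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider Ising models on $n$ spins whose coupling matrix has its eigenvalues in an interval of length $\beta$.
Kunisky (2023) gave evidence, and Galanis, Kalavasis, and Kandiros (2024) proved under $\NP \neq \RP$, that for each $\beta > 1$ there is a $\delta > 0$ for which the free energy cannot be approximated to within $\delta n$ in polynomial time.
We find the optimal $\delta$ for every $\beta > 1$.
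It is $\kappa(\beta)/2$, where
\[
\kappa(\beta) = \max_{r \geq 0}\left\{\log\cosh (r) - \frac{r^2}{2\beta}\right\} - \max_{s \geq 0}\left\{\EE\log\cosh (sG) - \frac{s^2}{2\beta}\right\}
\]
and $G$ is a standard Gaussian.
Every larger $\delta$ is achieved by a polynomial-time algorithm, and every smaller $\delta$ is $\NP$-hard.
We also show that $\kappa(\beta)$ is the threshold for the Kullback-Leibler divergence per spin between the output of a polynomial-time sampler and the Gibbs measure.
Our algorithms express the free energy as the value of a control problem on a random tree of constant size, and then round a semidefinite relaxation of that problem.
\end{abstract}

\section{Introduction}

A symmetric matrix $\bJ \in \RR^{n \times n}$ defines an Ising model on $\{\pm 1\}^n$, with Gibbs measure and partition function
\begin{equation}
\mu_{\bJ}(\bx) := \frac{1}{Z(\bJ)}\exp\left(\frac12 \bx^\top \bJ \bx\right), \qquad Z(\bJ) := \sum_{\bx \in \{\pm 1\}^n}\exp\left(\frac12 \bx^\top \bJ \bx\right).
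\end{equation}
We ask how accurately an efficient algorithm can estimate the free energy $\log Z(\bJ)$, or sample from $\mu_{\bJ}$, when it is promised only a bound on the \emph{width} $\lambda_{\max}(\bJ) - \lambda_{\min}(\bJ)$.
Following Kunisky~\cite{Kun24}, we call such algorithms \emph{general-purpose}.

\begin{definition}
An \emph{approximator} is a randomized algorithm mapping $\bJ$ to a real number.
It has \emph{error $\Delta(n)$ at width $\beta$} if, for every $\bJ$ of width at most $\beta$, its output is within $\Delta(n)$ of $\log Z(\bJ)$ with probability $1 - o(1)$.
\end{definition}

For $\beta \leq 1$, Glauber dynamics mixes in polynomial time~\cite{EKZ22,AJKPV21,CCYZ24}, and simulated annealing then gives approximators with arbitrarily small constant error.
For $\beta > 1$, the error must be proportional to $n$.

\begin{theorem}[\cite{Kun24,GKK24}]
\label{thm:known}
For each $\beta > 1$ there is a $\delta > 0$ such that no polynomial-time approximator has error $\delta n$ at width $\beta$, unless $\NP = \RP$.
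\end{theorem}

\noindent
This is the main theorem of~\cite{Kun24}, where it is derived from a conjecture on the hardness of testing in a spiked Wishart model~\cite{BKW20}.
The version assuming only $\NP \neq \RP$ was conjectured there and proved by Galanis, Kalavasis, and Kandiros~\cite{GKK24}.
Galanis, \v{S}tefankovi\v{c}, and Vigoda~\cite{GSV26} then showed that hardness is already present at width $1 + n^{-\gamma}$ for any $\gamma < 1/2$.

These results locate the width at which the problem becomes hard.
They do not say how well it can be solved beyond that width, that is, what the best $\delta$ in Theorem~\ref{thm:known} is.
We answer this question for all $\beta > 1$.

\subsection{Main Results}

Let $G \sim \sN(0,1)$ and $F(y) = F_\beta(y) := \log\cosh(y) - y^2/(2\beta)$.
Define
\begin{equation}
c_+(\beta) := \max_{r \geq 0} F(r), \qquad c_-(\beta) := \max_{s \geq 0} \EE F(sG), \qquad \kappa(\beta) := c_+(\beta) - c_-(\beta).
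\end{equation}
Up to an additive $\log 2$, the constant $c_+(\beta)$ is the limiting free energy per spin of the Curie-Weiss model.
The constant $c_-(\beta)$ is given by the same formula with a Gaussian field in place of a field of constant magnitude.

\begin{theorem}
\label{thm:free-energy}
Let $\beta > 1$ and $\delta > 0$.
\begin{enumerate}
\item If $\delta < \kappa(\beta)/2$, then no polynomial-time approximator has error $\delta n$ at width $\beta$, unless $\NP = \RP$.
\item If $\delta > \kappa(\beta)/2$, then some polynomial-time approximator has error $\delta n$ at width $\beta$.
\end{enumerate}
\end{theorem}

\noindent
The degree of the polynomial in the second part does not depend on $\beta$ or $\delta$.
We have $\kappa(\beta) > 0$ for all $\beta > 1$, and
\begin{equation}
\label{eq:kappa-asymp}
\kappa(1 + \epsilon) = \frac{\epsilon^2}{2} + O(\epsilon^3) \text{ as } \epsilon \to 0, \qquad \frac{\kappa(\beta)}{\beta} \to \frac12 - \frac1\pi \text{ as } \beta \to \infty.
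\end{equation}

Sampling to small total variation distance is hard at every width $\beta > 1$~\cite{GKK24}.
To measure how well one can sample there, we use the objective of variational inference, $\KL(\nu \,\|\, \mu) := \EE_{\bx \sim \nu}\log(\nu(\bx)/\mu(\bx))$.

\begin{definition}
A \emph{sampler} is a randomized algorithm mapping $\bJ$ to a point of $\{\pm 1\}^n$, whose law we denote $\samp(\bJ)$.
It has \emph{error $\Delta(n)$ at width $\beta$} if $\KL(\samp(\bJ) \,\|\, \mu_{\bJ}) \leq \Delta(n)$ for all sufficiently large $n$ and all $\bJ$ of width at most $\beta$.
\end{definition}

\begin{theorem}
\label{thm:sampling}
Let $\beta > 1$ and $\delta > 0$.
\begin{enumerate}
\item If $\delta < \kappa(\beta)$, then no polynomial-time sampler has error $\delta n$ at width $\beta$, unless $\NP = \RP$.
\item If $\delta > \kappa(\beta)$, then some polynomial-time sampler has error $\delta n$ at width $\beta$.
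\end{enumerate}
\end{theorem}

Finally, we let the width tend to 1.
At width $1 + n^{-\gamma}$, it is shown in~\cite{GSV26} that error $n^c$ is hard for some $c = c(\gamma) > 0$ and that error $O(n^{1 - \gamma})$ is achievable.
The correct order is $n^{1 - 2\gamma}$.

\begin{theorem}
\label{thm:window}
Let $\gamma \in (0, 1/2)$ be rational.
A polynomial-time approximator with error $\delta n^{1 - 2\gamma}$ at width $1 + n^{-\gamma}$ exists if $\delta > 3/8$.
Unless $\NP = \RP$, none exists if $\delta < 1/4$.
\end{theorem}

\noindent
We do not determine the optimal constant in Theorem~\ref{thm:window}.
In Theorems~\ref{thm:free-energy} and~\ref{thm:sampling}, only the case of $\delta$ exactly equal to the threshold is left undecided.

\subsection{Related Work}

\paragraph{Hardness under spectral constraints}
The proof in~\cite{Kun24} compares two rescaled low-rank projections: one whose range nearly contains a hypercube vector, and one whose range is uniformly random.
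Our hard instances are a worst-case version of this pair.
Remark~\ref{rem:comparison} compares the resulting constants.
The reductions of~\cite{GKK24,GSV26} start from Max-Cut and replace each vertex by a Curie-Weiss block.
We borrow this use of blocks, and as in~\cite{GSV26} we sum over all block magnetizations at once.
For the hard-core model, Ju, Liu, and Yin~\cite{JLY26} find a related quadratic dependence on the distance from criticality, up to unspecified constants, in the exponents of mixing times and inapproximability factors.

\paragraph{Grothendieck-type problems}
As $\beta \to \infty$, our problem turns into the maximization of a positive semidefinite quadratic form over the hypercube.
There, Nesterov's algorithm~\cite{Nes98} achieves the ratio $2/\pi$, which Bri\"et, Regev, and Saket~\cite{BRS17} proved optimal, building on Guruswami, Raghavendra, Saket, and Wu~\cite{GRSW16}.
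Since $c_-(\beta)/c_+(\beta) \to 2/\pi$, Theorem~\ref{thm:free-energy} is a positive-temperature counterpart of these results.
The subspaces in our reduction and their analysis come from~\cite{GRSW16,BRS17}.
Rounding with a rescaled Gaussian vector is familiar from the $L_p$ Grothendieck problem~\cite{KNS10}.
Our setting is not homogeneous and involves external fields, so we need a new inequality (Lemma~\ref{lem:scalar}) to analyze this rounding.

\paragraph{Convex relaxations of the free energy}
Relaxations of the Gibbs variational principle are studied in~\cite{Ris16,LR16,JKR19}.
They replace the entropy by a tractable surrogate, which is accurate when the model is close to mean-field.
A bound on the width does not ensure this.
We instead first reduce to a problem with no entropy term, at arbitrarily small cost per spin, and only then relax.
The reduction combines the stochastic control formula of F\"ollmer and of Bou\'e and Dupuis~\cite{Fol85,BD98,Leh13} with the sampled scenario trees of multistage stochastic programming~\cite{Sha06}.

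\paragraph{Other work on spectral conditions}
We use the Hubbard-Stratonovich representation of $\mu_{\bJ}$ as a mixture of product measures.
Bauerschmidt and Bodineau~\cite{BB19} observed that the mixing measure is log-concave below width 1, and the algorithm in Theorem~\ref{thm:window} builds on this.
The same representation is used in~\cite{KLR22} to allow a few outlying eigenvalues, and in~\cite{MR26} to show that the free energy of sparse models of width below 1 is a local quantity.
Mixing criteria that use more information about $\bJ$ than its width appear in~\cite{Wan26,GSZ26}.

\section{Notation}

We write $\ell(y) := \log\cosh(y)$ and $k(r) := \tanh(r)/r$.
The letter $G$ always denotes a standard Gaussian, and $\|\cdot\|$ is the Euclidean norm.
Expectations over $\bx$ or $\bsigma$ with no law indicated are uniform over a hypercube.
We usually omit the argument $\beta$ from $c_\pm$ and $\kappa$.

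Inputs have rational entries, and since $\kappa$ is continuous we may take a fixed $\beta$ to be rational.
We describe algorithms using real numbers.
Inverse polynomial precision suffices throughout; in particular, changing $\bJ$ by $O(1/n)$ in operator norm changes $\log Z(\bJ)$ and each $\log\mu_{\bJ}(\bx)$ by $O(1)$.

\section{Preliminaries}

Define the normalized partition function and the pressure by
\begin{equation}
\what Z(\bJ) := 2^{-n} Z(\bJ), \qquad p(\bJ) := \frac1n \log \what Z(\bJ).
\end{equation}

We first collect some facts about our constants.
The function $k$ decreases strictly from 1 to 0 on $(0,\infty)$.
Hence $v \mapsto \ell(\sqrt v)$ is concave and $\frac12$-Lipschitz on $[0,\infty)$.
We have $F'(r) = r(k(r) - 1/\beta)$, and Gaussian integration by parts gives $\frac{d}{ds}\EE F(sG) = s(\EE\sech^2(sG) - 1/\beta)$.
So, for $\beta > 1$, the maxima defining $c_+$ and $c_-$ are attained at the unique $r_\star, s_\star > 0$ with
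\begin{equation}
\label{eq:stationary}
k(r_\star) = \frac1\beta = \EE \sech^2(s_\star G),
\end{equation}
and $0 < c_- < c_+$.
Also, $F$ has a unique positive zero $r_0 > r_\star$, and is negative beyond it.

When $\beta = 1 + \epsilon$, Taylor expansion shows that $r_\star^2$, $s_\star^2$, and $r_0^2$ are $3\epsilon$, $\epsilon$, and $6\epsilon$ respectively, up to $O(\epsilon^2)$.
Since $\ell(y) = y^2/2 - y^4/12 + O(y^6)$, it follows that
\begin{equation}
\label{eq:c-asymp}
c_+ = \frac34\epsilon^2 + O(\epsilon^3), \qquad c_- = \frac14\epsilon^2 + O(\epsilon^3).
\end{equation}
Since $\ell(y) = |y| + O(1)$, we also have $c_+ = \beta/2 + O(1)$ and $c_- = \beta/\pi + O(1)$.
This gives~\eqref{eq:kappa-asymp}.

We next recall two tools from the literature, and prove the particular forms of them that we need.
The first concerns Label Cover.
An instance consists of a regular graph $(V,E)$ and a map $\pi_{e,v} : [R] \to [R']$ for each edge $e$ and each endpoint $v$ of $e$.
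A labeling $(i_v) \in [R]^V$ \emph{satisfies} $e = \{u,v\}$ if $\pi_{e,u}(i_u) = \pi_{e,v}(i_v)$.

\begin{theorem}[{\cite{GRSW16}; see also \cite[Theorem 2.9]{BGGLT18}}]
\label{thm:label-cover}
For each $\xi > 0$ there is an integer $D$ such that, for each $\theta > 0$, there are $R, R'$ for which the following holds.
It is $\NP$-hard to distinguish instances where some labeling satisfies all edges from instances where every labeling satisfies at most $\xi|E|$ edges, even among instances with these properties:
\begin{enumerate}
\item For each $v \in V$ and $i \neq i'$, at most a $\theta$ fraction of the edges $e \ni v$ have $\pi_{e,v}(i) = \pi_{e,v}(i')$.
\item Each preimage $\pi_{e,v}^{-1}(j)$ has at most $D$ elements.
\item For each $\alpha > 0$, every set of $\alpha|V|$ vertices induces at least $\alpha^2|E|/2$ edges.
\end{enumerate}
\end{theorem}

\begin{lemma}[Implicit in \cite{BRS17}]
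\label{lem:subspace}
For each $\alpha \in (0,1)$ there is an $R$ for which it is $\NP$-hard to distinguish the following cases, given a subspace $\sH \subseteq (\RR^R)^V$ specified by integer linear equations.
\begin{itemize}
\item \Yes: There is an $\bh \in \sH$ such that every $\bh_v$ is a standard basis vector.
\item \No: For every $\bh \in \sH$, fewer than $\alpha|V|$ of the $v \in V$ have both $\|\bh_v\| \leq 1$ and $\|\bh_v\|_\infty \geq \alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:label-cover} with $\xi := \alpha^6/100$ and then $\theta := \alpha^2/(4Q^2)$, where $Q := 16D^2/\alpha^2$.
Let $\sH$ be defined by
\begin{equation}
\label{eq:H}
\sum_{i \in \pi_{e,u}^{-1}(j)} h_u(i) = \sum_{i \in \pi_{e,v}^{-1}(j)} h_v(i) \quad \text{for all } e = \{u,v\} \in E \text{ and } j \in [R'].
\end{equation}
The indicator vectors of a labeling that satisfies all edges give the \Yes\ case.

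Suppose that the \No\ condition fails for some $\bh$, on a set $V'$ of at least $\alpha|V|$ vertices.
For $v \in V'$, let
\[
S_v := \{i : |h_v(i)| \geq \alpha/2\}, \qquad T_v := \{i : |h_v(i)| \geq \alpha/(4D)\}.
\]
Then $1 \leq |S_v| \leq 4/\alpha^2$ and $|T_v| \leq Q$.
Call an edge $e$ inside $V'$ \emph{good} if $\pi_{e,v}$ is injective on $T_v$ for both of its endpoints $v$.
At each $v \in V'$, injectivity fails for at most a $\theta Q^2/2$ fraction of the incident edges.
So there are at least $(\alpha^2/2 - \theta Q^2)|E| = \alpha^2|E|/4$ good edges.

Let $e = \{u,v\}$ be good, choose $i$ with $|h_u(i)| \geq \alpha$, and put $j := \pi_{e,u}(i)$.
On each side of~\eqref{eq:H}, at most one index belongs to the corresponding set $T_u$ or $T_v$, and the other indices contribute at most $\alpha/4$ in absolute value.
The left side therefore has absolute value at least $3\alpha/4$, and so some $i' \in \pi_{e,v}^{-1}(j)$ lies in $S_v$.
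Thus, labeling each $v \in V'$ by an independent uniform element of $S_v$ satisfies each good edge with probability at least $\alpha^4/16$.
Some labeling then satisfies at least $\alpha^6|E|/64 > \xi|E|$ edges.
\end{proof}

The second tool is a discrete-time form of the Bou\'e-Dupuis formula.
Adding $c\bI$ to $\bJ$ leaves $\mu_{\bJ}$ unchanged and adds $cn/2$ to $\log Z(\bJ)$.
\emph{When designing algorithms, we therefore always assume that $\bm 0 \preceq \bJ \preceq \beta\bI$.}
Set $\bA := \bJ^{1/2}$ and $\Lambda := \sqrt{\beta n}$, so that $\|\bA\bx\| \leq \Lambda$ on the hypercube.
For $g : \{\pm1\}^n \to \RR$, $t \in [0,1]$, and $\by \in \RR^n$, define
\begin{equation}
U_g(t,\by) := \log \EE_{\bx} \exp\left(g(\bx) + \langle \bA\bx, \by\rangle + \frac{1-t}{2}\|\bA\bx\|^2\right).
\end{equation}
Whatever $g$ is, this function is $\Lambda$-Lipschitz in $\by$.
At the endpoints,
\begin{equation}
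\label{eq:U-ends}
U_g(0,\bm 0) = \log\what Z(\bJ) + \log \EE_{\bx \sim \mu_{\bJ}} e^{g(\bx)}, \qquad U_0(1,\by) = \sum_{i=1}^n \ell\big((\bA\by)_i\big).
\end{equation}
Our algorithms use only $g = 0$; a different $g$ will be used to analyze the sampler.

\begin{lemma}[After \cite{Fol85,BD98}]
\label{lem:control}
Let $K \geq 1$ be an integer and let $U = U_g$.
\begin{enumerate}
\item For all $\by, \bu \in \RR^n$ and $t \in [0, 1 - 1/K]$, with $\bz \sim \sN(\bm 0, \bI/K)$,
\[
\EE\, U\left(t + \frac1K,\, \by + \frac{\bu}{K} + \bz\right) - \frac{\|\bu\|^2}{2K} \leq U(t,\by).
\]
\item Let $(\bB_t)$ be a standard Brownian motion in $\RR^n$. There is a bounded process $(\bv_t)$, with $\bv_t$ a function of $(\bB_{t'})_{t' \leq t}$, such that
\[
\EE\left[U\left(1,\, \bB_1 + \frac1K\sum_{j=0}^{K-1}\bv_{j/K}\right) - \frac1{2K}\sum_{j=0}^{K-1}\|\bv_{j/K}\|^2\right] \geq U(0,\bm 0) - \frac{\beta n}{\sqrt K}.
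\]
\end{enumerate}
\end{lemma}

\begin{proof}
Computing a Gaussian integral and then translating $\bz$ by $\bu/K$, we have
\[
e^{U(t,\by)} = \EE\, e^{U(t + 1/K,\, \by + \bz)} = \EE \exp\left(U\left(t + \frac1K,\, \by + \frac{\bu}{K} + \bz\right) - \langle \bu,\bz\rangle - \frac{\|\bu\|^2}{2K}\right).
\]
Jensen's inequality gives the first claim.

For the second, $e^U$ solves the backward heat equation, so $\partial_t U + \frac12\Delta U + \frac12\|\nabla U\|^2 = 0$.
The gradient and Hessian of $U$ in $\by$ are bounded, so the equation $d\bY_t = \nabla U(t,\bY_t)\,dt + d\bB_t$ with $\bY_0 = \bm 0$ has a strong solution.
Let $\bv_t := \nabla U(t,\bY_t)$.
By It\^o's formula,
\[
dU(t,\bY_t) = \frac12\|\bv_t\|^2\,dt + \langle \bv_t, d\bB_t\rangle, \qquad d\bv_t = \nabla^2U(t,\bY_t)\,d\bB_t.
\]
The first identity gives
\begin{equation}
\label{eq:follmer}
U(0,\bm 0) = \EE\left[U\left(1,\, \bB_1 + \int_0^1\bv_t\,dt\right) - \frac12\int_0^1\|\bv_t\|^2\,dt\right].
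\end{equation}
The second shows that $(\bv_t)$ is a martingale.
Thus $\EE\|\bv_t\|^2$ is nondecreasing and at most $\Lambda^2$, and
\[
\EE\int_0^1 \|\bv_t - \bv_{\lfloor Kt\rfloor/K}\|^2\,dt \leq \frac1K\sum_{j=0}^{K-1}\left(\EE\|\bv_{(j+1)/K}\|^2 - \EE\|\bv_{j/K}\|^2\right) \leq \frac{\Lambda^2}{K}.
\]
Now replace $\bv_t$ by $\bv_{\lfloor Kt\rfloor/K}$ in~\eqref{eq:follmer}.
The expected quadratic cost does not increase.
Since $U(1,\cdot)$ is $\Lambda$-Lipschitz, the expectation of the first term decreases by at most $\Lambda^2/\sqrt K$.
\end{proof}

\section{Proof of Theorem~\ref{thm:free-energy}}

Both halves of the proof come down to the difference between a field of constant magnitude and a Gaussian field.
For hardness, we build a subspace that either contains a hypercube vector, or contains only vectors whose entries look like mixtures of centered Gaussians.
The associated pressure is then at least about $c_+$ in the first case and at most about $c_-$ in the second.
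For the algorithm, we turn the free energy into a maximization problem in $O(n)$ real variables.
We then show that Gaussian rounding for this problem never loses more than $c_+ - c_-$ per spin.

\subsection{Hardness}
\label{sec:hardness}

Let $\sH$ be an instance from Lemma~\ref{lem:subspace} and let $N := 2^R|V|$.
For $\bh \in \sH$, let $\by^{\bh} \in \RR^N$ have entries $\langle \bh_v, \bsigma\rangle$, indexed by $(v,\bsigma) \in V \times \{\pm1\}^R$.
Let $\bP$ be the orthogonal projection onto $\{\by^{\bh} : \bh \in \sH\}$, a rational matrix computable in polynomial time.
For an integer $L \geq 2/\tanh(r_\star)$, set
\begin{equation}
\label{eq:hard-J}
n := NL, \qquad \bJ := \beta\, \bP \otimes \frac{\bm 1_L\bm 1_L^\top}{L}.
\end{equation}
This is $\beta$ times a projection, so its width is at most $\beta$.
Our error terms will be
\begin{equation}
\eta_L := \frac{2\beta + \log(L+1)}{L}, \qquad \zeta_\alpha := \alpha c_+ + \frac{\alpha^2 r_0^4}{3}.
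\end{equation}

View $\bx \in \{\pm1\}^n$ as $N$ blocks of $L$ spins, and let $\bw(\bx) \in [-1,1]^N$ be the vector of block averages.
Then $\bx^\top\bJ\bx = \beta L\|\bP\bw(\bx)\|^2$.
Define
\[
I(q) := \sup_{y \in \RR}\{qy - \ell(y)\}, \qquad \Psi(\bw) := \frac1N\left(\frac\beta2\|\bP\bw\|^2 - \sum_{j=1}^N I(w_j)\right).
\]
By the usual entropy bounds on binomial coefficients, the average of $L$ uniform signs takes each of its possible values $q$ with probability between $e^{-LI(q)}/(L+1)$ and $e^{-LI(q)}$.
So, for each of the $(L+1)^N \leq e^{n\eta_L}$ possible values $\bw$ of $\bw(\bx)$,
\begin{equation}
\label{eq:types}
(L+1)^{-N}e^{n\Psi(\bw)} \leq 2^{-n}\sum_{\bx : \bw(\bx) = \bw}\exp\left(\frac12\bx^\top\bJ\bx\right) \leq e^{n\Psi(\bw)}.
\end{equation}

\begin{lemma}
\label{lem:yes}
In the \Yes\ case, $p(\bJ) \geq c_+ - \eta_L$.
\end{lemma}

\begin{proof}
The range of $\bP$ contains some $\by \in \{\pm1\}^N$, and $\Psi(q\by) = \beta q^2/2 - I(q)$.
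At $q_\star := \tanh(r_\star) = r_\star/\beta$ we have $I(q_\star) = q_\star r_\star - \ell(r_\star)$, so $\Psi(q_\star\by) = c_+$.
Choose a possible block average $q \in [q_\star - 2/L, q_\star]$.
Then $q \geq 0$, so $I(q) \leq I(q_\star)$ and $\Psi(q\by) \geq c_+ - 2\beta/L$.
The claim follows from the lower bound in~\eqref{eq:types}.
\end{proof}

\begin{lemma}
\label{lem:no}
In the \No\ case, $\Psi(\bw) \leq c_- + \zeta_\alpha$ for all $\bw \in [-1,1]^N$, and $p(\bJ) \leq c_- + \zeta_\alpha + \eta_L$.
\end{lemma}

\begin{proof}
The second claim follows from the first by~\eqref{eq:types}.
For the first, let $\by := \beta\bP\bw$, which equals $\by^{\bh}$ for some $\bh \in \sH$.
We have $\frac\beta2\|\bP\bw\|^2 = \langle\by,\bw\rangle - \|\by\|^2/(2\beta)$ and $y_jw_j - I(w_j) \leq \ell(y_j)$.
Therefore
\[
\Psi(\bw) \leq \frac1N\sum_{j=1}^N F(y_j) = \frac1{|V|}\sum_{v \in V}\EE_{\bsigma}F(\langle\bh_v,\bsigma\rangle).
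\]
We split the vertices into three classes.

If $\|\bh_v\| > r_0$, then concavity of $F(\sqrt{\,\cdot\,})$ bounds the term of $v$ by $F(\|\bh_v\|) < 0 < c_-$.

If $\|\bh_v\| \leq r_0$ and $\|\bh_v\|_\infty < \alpha r_0$, we use Lindeberg's method and replace the $\sigma_i$ by independent standard Gaussians one at a time.
The first three moments agree, the fourth moments are 1 and 3, and $|F^{(4)}| = 2\,|1 - 3\tanh^2|\,(1 - \tanh^2) \leq 2$.
By Taylor's theorem,
\[
\EE_{\bsigma}F(\langle\bh_v,\bsigma\rangle) \leq \EE F(\|\bh_v\|G) + \frac{2(1+3)}{24}\sum_{i=1}^R h_v(i)^4 \leq c_- + \frac{\alpha^2r_0^4}{3}.
\]

Fewer than $\alpha|V|$ vertices remain, by the \No\ condition applied to $\bh/r_0$.
Each of their terms is at most $c_+$, and summing over the three classes gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free-energy}, Part 1]
Choose constants $\alpha$ and $L$ with $\zeta_\alpha + 2\eta_L < \kappa - 2\delta$.
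By Lemmas~\ref{lem:yes} and~\ref{lem:no}, the possible values of $p(\bJ)$ in the two cases are separated by a fixed interval of length greater than $2\delta$.
An approximator with error $\delta n$ thus decides the problem of Lemma~\ref{lem:subspace} with high probability.
This gives $\NP \subseteq \mathsf{BPP}$, and hence $\NP = \RP$.
\end{proof}

\subsection{The Algorithm}
\label{sec:algorithm}

Fix an integer $K \geq 1$ and let $M := K^3$.
Consider the complete $M$-ary rooted tree of depth $K$, and write $|a|$ for the depth of a node $a$.
Give each node $b$ other than the root an independent vector $\bz_b \sim \sN(\bm 0, \bI_n/K)$.

A \emph{control} $\bu$ assigns a vector $\bu_a \in \RR^n$ to each internal node $a$.
It determines a \emph{state} $\by_a \in \RR^n$ at each node: the state of the root is $\bm 0$, and
\begin{equation}
\by_b := \by_a + \frac{\bu_a}{K} + \bz_b \quad \text{for each child } b \text{ of } a.
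\end{equation}
We write $\by_a^0$ for the states under the zero control.
Define
\begin{equation}
\|\bu\|_*^2 := \frac1K\sum_{|a| < K}\frac{\|\bu_a\|^2}{M^{|a|}}, \qquad T_g(\bu) := \frac1{M^K}\sum_{|b| = K}U_g(1,\by_b) - \frac12\|\bu\|_*^2, \qquad T_g^\star := \sup_{\bu}T_g(\bu).
\end{equation}
Note that $\|\bu\|_*^2$ is the mean of $\|\bu_a\|^2$ over a uniform proper ancestor $a$ of a uniform leaf.

Unlike the process in Lemma~\ref{lem:control}, a control may depend on all of the $\bz_b$, including those in its future.
The next lemma shows that this is of little use, because each $\bu_a$ is shared by many children.

\begin{lemma}
\label{lem:tree}
For every fixed $g$, we have $\Var(T_g^\star) \leq \beta n$ and
\[
-\frac{\beta n}{\sqrt K} \leq \EE\, T_g^\star - U_g(0,\bm 0) \leq \frac{4\beta n}{\sqrt K}.
\]
\end{lemma}

\begin{proof}
For fixed $\bu$, the gradient of $T_g(\bu)$ with respect to the standard Gaussian vector $\sqrt K\bz_b$ has norm at most $M^{-|b|}\Lambda/\sqrt K$.
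The squares of these bounds sum to at most $\Lambda^2$.
So $T_g^\star$ is a $\Lambda$-Lipschitz function of a standard Gaussian vector, and the Gaussian Poincar\'e inequality gives the variance bound.

For the lower bound, realize each $\bz_b$ as the endpoint of an independent Brownian motion run for time $1/K$.
Concatenating these from the root to $a$ gives a Brownian path on $[0,|a|/K]$.
Let $\bu_a$ be the vector $\bv_{|a|/K}$ of Lemma~\ref{lem:control} evaluated on this path.
Then $T_g(\bu)$ is an average, over the leaves, of copies of the random variable in the second part of that lemma.
Taking expectations gives the lower bound.

For the upper bound, the supremum $T_g^\star$ is attained, since $U_g(1,\cdot)$ is Lipschitz and the cost is quadratic.
At a maximizer $\bu$, the first-order condition says that $\bu_a$ is the average of $\nabla U_g(1,\by_b)$ over the leaves $b$ below $a$.
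Hence $\|\bu_a\| \leq \Lambda$ for all $a$.
For an internal node $a$, put $t := (|a|+1)/K$ and define
\[
\Delta_a := \sup_{\|\bw\| \leq \Lambda}\left\{\frac1M\sum_{b \text{ child of } a}U_g(t,\, \by_a^0 + \bw + \bz_b) - \EE_{\bz}\,U_g(t,\, \by_a^0 + \bw + \bz)\right\},
\]
where $\bz \sim \sN(\bm 0,\bI/K)$ is independent of the tree.
At the maximizer, the vector $\bw = \by_a - \by_a^0 + \bu_a/K$ has norm at most $\Lambda$.
The first part of Lemma~\ref{lem:control} therefore gives
\[
\frac1M\sum_{b \text{ child of } a}U_g\left(\frac{|b|}{K},\by_b\right) - \frac{\|\bu_a\|^2}{2K} \leq U_g\left(\frac{|a|}{K},\by_a\right) + \Delta_a.
\]
Multiply by $M^{-|a|}$ and sum over internal nodes.
The sum telescopes to
\begin{equation}
\label{eq:telescope}
T_g^\star \leq U_g(0,\bm 0) + \sum_{|a| < K}M^{-|a|}\Delta_a.
\end{equation}

To bound $\EE\Delta_a$, condition on $\by_a^0$, which is independent of the vectors $\bz_b$ at the children of $a$.
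For fixed $\bw$, the expression in braces is a centered $\Lambda/\sqrt{KM}$-Lipschitz function of a standard Gaussian vector, so it is subgaussian with variance proxy $\Lambda^2/(KM)$.
It is also $2\Lambda$-Lipschitz in $\bw$.
The ball of radius $\Lambda$ has a $\Lambda/K^2$-net with at most $(3K^2)^n \leq e^{2Kn}$ points.
By the bound on the expected maximum of subgaussian variables, and since $n \leq \Lambda^2$,
\[
\EE\Delta_a \leq \frac{2\Lambda^2}{K^2} + \frac{\Lambda}{\sqrt{KM}}\sqrt{4Kn} \leq \frac{4\Lambda^2}{K^{3/2}}.
\]
The weights $M^{-|a|}$ in~\eqref{eq:telescope} sum to $K$, and the upper bound follows.
\end{proof}

It now suffices to approximate $T_0^\star$.
For this we use the following inequality, whose proof we postpone to Section~\ref{sec:scalar}.
Equality holds in it at $(m,r) = (0,r_\star)$, which corresponds to the instances of Section~\ref{sec:hardness}.

\begin{lemma}
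\label{lem:scalar}
Let $\beta > 1$ and $\tau := s_\star/r_\star$.
Then $\tau < 1$, and for all $m \in \RR$ and $r \geq 0$,
\begin{equation}
\Gamma(m,r) := \ell\left(\sqrt{m^2 + r^2}\right) - \EE\,\ell(m + \tau rG) - \frac{(1-\tau^2)r^2}{2\beta} \leq \kappa.
\end{equation}
\end{lemma}

\begin{lemma}
\label{lem:rounding}
Suppose we are given finitely many $\omega_j \geq 0$, $h_j \in \RR$, and $\bc_j \in \RR^d$ with $\sum_j\omega_j = n$ and $\sum_j\omega_j\bc_j\bc_j^\top \preceq \beta\bI$.
Let
\[
T(\bw) := \sum_j\omega_j\,\ell(h_j + \langle\bc_j,\bw\rangle) - \frac12\|\bw\|^2.
\]
In polynomial time, one can compute a number $S$ and a Gaussian measure $\mathcal G$ on $\RR^d$ such that
\[
\max_{\bw}T(\bw) - 1 \leq S \leq \EE_{\bw \sim \mathcal G}\,T(\bw) + \kappa n.
\]
\end{lemma}

\begin{proof}
Consider the convex body of pairs $(\bar{\bw},\bX)$ with $\bX \succeq \bar{\bw}\bar{\bw}^\top$ and $\Tr\bX \leq \beta n$.
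On it, define
\[
\Phi(\bar{\bw},\bX) := \sum_j\omega_j\,\ell\left(\sqrt{h_j^2 + 2h_j\langle\bc_j,\bar{\bw}\rangle + \bc_j^\top\bX\bc_j}\right) - \frac12\Tr\bX.
\]
The expressions under the square roots are affine and nonnegative, so $\Phi$ is concave and Lipschitz.
The ellipsoid method thus finds, in polynomial time, a feasible pair whose value $S := \Phi(\bar{\bw},\bX)$ is within 1 of the maximum.

A maximizer $\bw$ of $T$ satisfies $\bw = \sum_j\omega_j\tanh(h_j + \langle\bc_j,\bw\rangle)\bc_j$.
By the Cauchy-Schwarz inequality, $\|\bw\|^2 \leq \sum_j\omega_j|\langle\bc_j,\bw\rangle| \leq \sqrt{\beta n}\,\|\bw\|$.
So $(\bw,\bw\bw^\top)$ is feasible.
Its value is $T(\bw)$, which proves the first inequality.

For the second, let $\bSigma := \bX - \bar{\bw}\bar{\bw}^\top$ and $\mathcal G := \sN(\bar{\bw},\tau^2\bSigma)$.
Put $m_j := h_j + \langle\bc_j,\bar{\bw}\rangle$ and $r_j := (\bc_j^\top\bSigma\bc_j)^{1/2}$.
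Then $\sum_j\omega_jr_j^2 \leq \beta\Tr\bSigma$.
By Lemma~\ref{lem:scalar},
\begin{align*}
S - \EE_{\bw \sim \mathcal G}\,T(\bw)
&= \sum_j\omega_j\left[\ell\left(\sqrt{m_j^2 + r_j^2}\right) - \EE\,\ell(m_j + \tau r_jG)\right] - \frac{1-\tau^2}{2}\Tr\bSigma \\
&\leq \sum_j\omega_j\,\Gamma(m_j,r_j) \leq \kappa n. \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free-energy}, Part 2]
Choose $K$ with $4\beta/\sqrt K < \delta - \kappa/2$, and draw the vectors $\bz_b$.
We check that $T_0$ has the form required by Lemma~\ref{lem:rounding}.
Identify the space of controls, with the norm $\|\cdot\|_*$, with Euclidean space $\RR^d$; here $d \leq KM^Kn$.
Let $j$ range over pairs of a leaf $b$ and a coordinate $i \in [n]$, and set
\[
\omega_j := M^{-K}, \qquad h_j := (\bA\by_b^0)_i, \qquad \langle\bc_j,\bu\rangle := \big(\bA(\by_b - \by_b^0)\big)_i.
\]
Then $T = T_0$ by~\eqref{eq:U-ends}, and $\sum_j\omega_j = n$.
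The vector $\by_b - \by_b^0$ is the average of $\bu_a$ over the $K$ proper ancestors $a$ of $b$.
By convexity of the squared norm,
\[
\sum_j\omega_j\langle\bc_j,\bu\rangle^2 \leq \frac{\beta}{M^K}\sum_{|b| = K}\|\by_b - \by_b^0\|^2 \leq \beta\|\bu\|_*^2.
\]

Lemma~\ref{lem:rounding} now yields a number $S \in [T_0^\star - 1, T_0^\star + \kappa n]$, and we output $S - \kappa n/2 + n\log 2$.
By~\eqref{eq:U-ends}, Lemma~\ref{lem:tree}, and Chebyshev's inequality, with probability $1 - o(1)$ we have
\[
|T_0^\star - \log\what Z(\bJ)| \leq \frac{4\beta n}{\sqrt K} + n^{2/3}.
\]
On this event the error is at most $\kappa n/2 + 4\beta n/\sqrt K + n^{2/3} + 1$, which is less than $\delta n$ for large $n$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:scalar}}
\label{sec:scalar}

We will show that $(0,r_\star)$ is the only critical point of $\Gamma$ with $r > 0$.
For $x \in \RR$ and $v \geq 0$, let
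\[
\psi(x,v) := \EE\tanh(x + \sqrt v\,G), \qquad \phi(x,v) := -\psi_{xx}(x,v),
\]
where the subscripts $x$ and $v$ denote partial derivatives.
Both functions are odd in $x$ and solve the heat equation, so $\psi_v = -\phi/2$ and $\phi_v = \phi_{xx}/2$.
Write $\phi_0(x) := \phi(x,0) = 2\tanh(x)\sech^2(x)$.
Direct differentiation gives
\begin{equation}
\label{eq:phi0}
\frac{\phi_0''(x)}{\phi_0(x)} = 12\tanh^2(x) - 8, \qquad \frac{x\phi_0'(x)}{\phi_0(x)} = \frac{2x}{\sinh(2x)} - 2x\tanh(x).
\end{equation}
On $(0,\infty)$, the first of these is strictly increasing and the second is strictly decreasing.
We begin by propagating this monotonicity along the heat flow, using the total positivity of the heat kernel~\cite{Kar68}.

\begin{lemma}
\label{lem:ratio}
For $x, v > 0$, we have $\phi(x,v) > 0$.
For each $\theta \in (0,1)$, the ratio $\phi(\theta x,v)/\phi(x,v)$ is nondecreasing in $x$ and nonincreasing in $v$.
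\end{lemma}

\begin{proof}
For any bounded odd function $f$,
\[
\EE f(x + \sqrt v\,G) = \sqrt{\frac{2}{\pi v}}\;e^{-x^2/(2v)}\int_0^\infty f(y)\,e^{-y^2/(2v)}\sinh(xy/v)\,dy.
\]
Taking $f = \phi_0$ shows positivity.
It also follows that $\EE f(x + \sqrt v\,G)/\phi(x,v)$ is the mean of $f/\phi_0$ under the probability density on $(0,\infty)$ proportional to $\phi_0(y)e^{-y^2/(2v)}\sinh(xy/v)$.
For $x' > x$, the likelihood ratio $\sinh(x'y/v)/\sinh(xy/v)$ increases in $y$, because $z\coth(z)$ increases in $z > 0$.
So these densities are stochastically increasing in $x$.
Consequently, if $f/\phi_0$ is monotone on $(0,\infty)$, then its mean is monotone in $x$ in the same direction.

Apply this to the two functions in~\eqref{eq:phi0}.
The choice $f = \phi_0''$ shows that $\phi_{xx}/\phi$ is nondecreasing in $x$.
For $f(y) = y\phi_0'(y)$, Gaussian integration by parts gives $\EE f(x + \sqrt v\,G) = x\phi_x + v\phi_{xx}$, so $(x\phi_x + v\phi_{xx})/\phi$ is nonincreasing in $x$.
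Subtracting, $x\phi_x/\phi$ is nonincreasing in $x$.
Therefore
\begin{align*}
x\,\partial_x\log\frac{\phi(\theta x,v)}{\phi(x,v)} &= \frac{\theta x\,\phi_x(\theta x,v)}{\phi(\theta x,v)} - \frac{x\,\phi_x(x,v)}{\phi(x,v)} \geq 0, \\
2\,\partial_v\log\frac{\phi(\theta x,v)}{\phi(x,v)} &= \frac{\phi_{xx}(\theta x,v)}{\phi(\theta x,v)} - \frac{\phi_{xx}(x,v)}{\phi(x,v)} \leq 0. \qedhere
\end{align*}
\end{proof}

\begin{lemma}
\label{lem:crossing}
We have $\tau < \sqrt{2/\pi}$.
For $r > 0$, the difference $\psi_x(0,\tau^2r^2) - k(r)$ has the same sign as $r - r_\star$.
\end{lemma}

\begin{proof}
Since $\sech^2(x) = \int_x^\infty\phi_0$, any random variable $Y \geq 0$ satisfies
\[
\EE\sech^2(rY) = r\int_0^\infty\phi_0(ry)\Pr[Y \leq y]\,dy.
\]
The left side is $\psi_x(0,\tau^2r^2)$ when $Y = \tau|G|$, and is $k(r)$ when $Y$ is uniform on $[0,1]$.
Thus
\begin{equation}
\label{eq:crossing}
\psi_x(0,\tau^2r^2) - k(r) = r\int_0^\infty\phi_0(ry)H(y)\,dy, \qquad H(y) := \Pr[\tau|G| \leq y] - \min\{y,1\}.
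\end{equation}
The function $H$ vanishes at 0, is strictly concave on $[0,1]$, and is negative on $[1,\infty)$.
By~\eqref{eq:stationary}, the integral vanishes at $r = r_\star$, so $H$ is positive somewhere.
Hence $H'(0) = \sqrt{2/\pi}/\tau - 1 > 0$, and there is a $y_0$ with $H > 0$ on $(0,y_0)$ and $H < 0$ on $(y_0,\infty)$.

Let $q(y) := \phi_0(ry)/\phi_0(r_\star y)$.
Using again that the integral in~\eqref{eq:crossing} vanishes at $r_\star$, we may rewrite its value at $r$ as
\[
\int_0^\infty\phi_0(r_\star y)\,H(y)\,\big(q(y) - q(y_0)\big)\,dy.
\]
Since $x\phi_0'/\phi_0$ is strictly decreasing, $q$ is strictly decreasing if $r > r_\star$ and strictly increasing if $r < r_\star$.
So the integrand has the sign of $r - r_\star$ for all $y \neq y_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
Lemma~\ref{lem:crossing} gives $\tau < 1$, and the definitions give $\Gamma(0,r_\star) = \kappa > 0$.
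Because $\ell$ is convex and 1-Lipschitz,
\[
\Gamma(m,r) \leq \min\left\{r, \frac{r^2}{2|m|}\right\} - \frac{(1-\tau^2)r^2}{2\beta}.
\]
So $\Gamma \leq 0$ outside a bounded set.
Also, $\Gamma$ is even in $m$ and $\Gamma(m,0) = 0$.
Thus $\Gamma$ attains its maximum at a critical point $(m,r)$ with $m \geq 0$ and $r > 0$.
With $\rho := \sqrt{m^2 + r^2}$, the equations $\partial_r\Gamma = 0$ and $\partial_m\Gamma = 0$ read
\begin{align}
(1-\tau^2)\left(k(\rho) - \frac1\beta\right) &= \tau^2\left(\psi_x(m,\tau^2r^2) - k(\rho)\right), \label{eq:crit-r} \\
\psi(m,\tau^2r^2) &= m\,k(\rho). \label{eq:crit-m}
\end{align}

Suppose first that $m = 0$.
The left side of~\eqref{eq:crit-r} then has the sign of $r_\star - r$, while by Lemma~\ref{lem:crossing} the right side has the sign of $r - r_\star$.
So $r = r_\star$, and the maximum is $\kappa$.

It remains to rule out $m > 0$.
In that case, since $\psi(\cdot,\tau^2r^2)$ vanishes at 0 and is strictly concave on $[0,\infty)$, equation~\eqref{eq:crit-m} gives $\psi_x(m,\tau^2r^2) < k(\rho)$.
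Then~\eqref{eq:crit-r} gives $k(\rho) < 1/\beta$, that is, $\rho > r_\star$.
For $x \in (0,\rho]$, define
\[
v(x) := \tau^2(\rho^2 - x^2), \qquad C(x) := \frac{\psi(x,v(x))}{x}.
\]
By Lemma~\ref{lem:crossing}, by~\eqref{eq:crit-m}, and by the definition of $k$, respectively,
\begin{equation}
\label{eq:three-points}
\lim_{x \to 0}C(x) = \psi_x(0,\tau^2\rho^2) > k(\rho), \qquad C(m) = k(\rho), \qquad C(\rho) = k(\rho).
\end{equation}
Using $x\psi_x - \psi = -\int_0^x y\,\phi(y,v)\,dy$ and $\psi_v = -\phi/2$, we compute for $x \in (0,\rho)$ that
\[
C'(x) = \phi(x,v(x))\left[\tau^2 - \int_0^1\theta\,\frac{\phi(\theta x,v(x))}{\phi(x,v(x))}\,d\theta\right].
\]
Since $v(x)$ is decreasing, Lemma~\ref{lem:ratio} shows that the bracket is nonincreasing in $x$.
By the first two relations in~\eqref{eq:three-points}, it is negative somewhere in $(0,m)$.
It is therefore negative on all of $[m,\rho)$, and so $C(\rho) < C(m)$.
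This contradicts~\eqref{eq:three-points}.
\end{proof}

\begin{remark}
\label{rem:comparison}
Under the Wishart conjecture, the argument of~\cite{Kun24} separates the pressure $c_+$ from the annealed bound $\frac12(\beta - 1 - \log\beta)$.
This bound agrees with $c_-$ to leading order as $\beta \to 1$, so our algorithm shows that the separation in~\cite{Kun24} is asymptotically the best possible in that limit.
For every fixed $\beta > 1$, however, $c_-$ is strictly smaller.
Indeed, both quantities vanish at $\beta = 1$, and by~\eqref{eq:stationary} and the Cauchy-Schwarz inequality,
\[
2c_-'(\beta) = \frac{s_\star^2}{\beta^2} = \big(\EE\, G\tanh(s_\star G)\big)^2 < \EE\tanh^2(s_\star G) = 1 - \frac1\beta.
\]
As $\beta \to \infty$, the separation in~\cite{Kun24} grows like $\frac12\log\beta$, whereas $\kappa(\beta)$ grows linearly.
\end{remark}

\begin{remark}
The threshold in Theorem~\ref{thm:free-energy} is unchanged if the model may also have an external field $\bh \in \RR^n$.
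One runs the same algorithm with $g(\bx) = \langle\bh,\bx\rangle$ in place of $g = 0$, which only shifts the numbers $h_j$ in Lemma~\ref{lem:rounding}.
\end{remark}

\section{Proof of Theorem~\ref{thm:sampling}}

For hardness, we show that a good sampler produces a witness that an instance is not in the \No\ case.

\begin{proof}[Proof of Theorem~\ref{thm:sampling}, Part 1]
Let $\eta := (\kappa - \delta)/4$, and take the matrix~\eqref{eq:hard-J} with constants $\alpha$ and $L$ such that $\zeta_\alpha \leq \eta$ and $2\eta_L \leq \eta$.
Draw $\bx$ from $\nu := \samp(\bJ)$.
Compute $\Psi(\bw(\bx))$ accurately enough to accept whenever it exceeds $c_- + 2\eta$ and to reject whenever it is at most $c_- + \eta$.
By Lemma~\ref{lem:no}, we always reject in the \No\ case.

In the \Yes\ case, let $B := \{\bx : \Psi(\bw(\bx)) \leq c_- + 2\eta\}$.
By~\eqref{eq:types} and Lemma~\ref{lem:yes},
\[
\frac1n\log\mu_{\bJ}(B) \leq (c_- + 2\eta + \eta_L) - (c_+ - \eta_L) \leq -(\delta + \eta).
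\]
The data processing inequality gives
\[
\delta n \geq \KL(\nu \,\|\, \mu_{\bJ}) \geq \nu(B)\log\frac{1}{\mu_{\bJ}(B)} - \log 2.
\]
So $\nu(B) \leq \delta/(\delta + \eta) + o(1)$, and we accept with probability bounded away from zero.
Repeating a constant number of times shows that $\NP = \RP$.
\end{proof}

The sampler reads its output off a random leaf of the tree.
We bound its divergence by applying Lemma~\ref{lem:tree} to its own log-likelihood ratio, which is possible because that lemma is uniform in $g$.

\begin{proof}[Proof of Theorem~\ref{thm:sampling}, Part 2]
Choose $K$ with $5\beta/\sqrt K < \delta - \kappa$.
Draw the vectors $\bz_b$, apply Lemma~\ref{lem:rounding} to $T_0$ as in Section~\ref{sec:algorithm}, and draw a control $\bu \sim \mathcal G$.
Choose a leaf $b$ uniformly at random, and output a sample from the product measure $\nu_b(\bx) \propto \exp(\langle\bx,\bA\by_b\rangle)$.

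Let $\nu$ be the law of the output, averaged over all of this randomness.
It has full support, so $g := \log(\nu/\mu_{\bJ})$ is a finite deterministic function.
By~\eqref{eq:U-ends}, $U_g(0,\bm 0) = \log\what Z(\bJ)$.
For each leaf $b$, Jensen's inequality gives
\[
U_g(1,\by_b) - U_0(1,\by_b) = \log\EE_{\bx \sim \nu_b}e^{g(\bx)} \geq \EE_{\bx \sim \nu_b}\,g(\bx).
\]
Average this over the leaf, the control, and the tree.
Using Lemma~\ref{lem:rounding} and then Lemma~\ref{lem:tree},
\begin{align*}
\KL(\nu \,\|\, \mu_{\bJ}) = \EE_{\bx \sim \nu}\,g(\bx)
&\leq \EE\,T_g(\bu) - \EE\,T_0(\bu) \\
&\leq \EE\,T_g^\star - \EE\,T_0^\star + \kappa n + 1 \\
&\leq \frac{5\beta n}{\sqrt K} + \kappa n + 1.
\end{align*}
This is at most $\delta n$ for large $n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:window}}

Write $\epsilon := n^{-\gamma}$ and $\beta := 1 + \epsilon$, so that $n^{1-2\gamma} = \epsilon^2n$.

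\begin{proof}[Proof of Theorem~\ref{thm:window}]
Suppose first that $\delta < 1/4$.
Lemma~\ref{lem:subspace} does not involve $\beta$, and Lemmas~\ref{lem:yes} and~\ref{lem:no} are non-asymptotic, so they all still apply.
Take $\alpha$ constant and $L := N^C$, where $C$ is an integer with $2\gamma(C+1) < C$.
Then $n = N^{C+1}$ and $\eta_L = O(N^{-C}\log N) = o(\epsilon^2)$.
The condition $L \geq 2/\tanh(r_\star)$ holds for large $N$, since $r_\star \sim \sqrt{3\epsilon}$.
By~\eqref{eq:c-asymp} and $r_0^2 \sim 6\epsilon$, the bounds on the pressure in the two cases differ by
\[
\kappa - \zeta_\alpha - 2\eta_L = \left(\frac12 - \frac{3\alpha}{4} - 12\alpha^2 + o(1)\right)\epsilon^2.
\]
For small enough $\alpha$ this exceeds $2\delta\epsilon^2$, and we conclude as in Section~\ref{sec:hardness}.

Now suppose that $\delta > 3/8$.
Let $\widetilde F$ equal $c_+$ on $[-r_\star,r_\star]$ and equal $F$ elsewhere.
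Then $0 \leq \widetilde F - F \leq c_+$.
Moreover $\widetilde F$ is concave, because $F'(r_\star) = 0$ and $F''(y) = \sech^2(y) - 1/\beta < k(y) - 1/\beta \leq 0$ for $y \geq r_\star$.
Since $\bA^2 \preceq \beta\bI$, the function
\[
f(\bz) := \exp\left(\sum_{i=1}^n\widetilde F\big((\bA\bz)_i\big) + \frac{\|\bA\bz\|^2}{2\beta} - \frac{\|\bz\|^2}{2}\right)
\]
is log-concave.
With $F$ in place of $\widetilde F$, its integral would be $(2\pi)^{n/2}\what Z(\bJ)$.
Therefore
\[
0 \leq \log\left((2\pi)^{-n/2}\int_{\RR^n}f\right) - \log\what Z(\bJ) \leq c_+n.
\]
The function $\widetilde F(y) + y^2/(2\beta)$ is even, convex, and 1-Lipschitz, so
\[
e^{-\|\bz\|^2/2} \leq f(\bz)/f(\bm 0) \leq e^{\Lambda\|\bz\| - \|\bz\|^2/2}.
\]
Thus $f$ is an efficiently computable log-concave function that is maximized at the origin, is within a constant factor of its maximum on the unit ball, and has polynomially bounded second moment once normalized.
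The integral of such a function can be estimated to within a factor of 2 in randomized polynomial time, with high probability~\cite{LV06}.
Subtracting $c_+n/2$ from the resulting estimate of $\log\what Z(\bJ)$ leaves an error of at most $c_+n/2 + \log 2 = (3/8 + o(1))\epsilon^2n$.
\end{proof}

\end{document}
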